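# Large values of quadratic $L$-functions without the Riemann Hypothesis

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The value $L(1,\chi)$ is large when $\chi(p)=1$ for most small primes $p$, and small when $\chi$ imitates the Liouville function. Any finite pattern of signs is taken by some quadratic character, provided that we do not care about its conductor. This is the starting point of Granville and Soundararajan [10], who asked how negative the truncation $\sum_{n\le N}\chi(n)/n$ can be (see [11] for recent progress). In this note we restrict the conductor, and use truncations to study how extreme $L(1,\chi)$ and $L(\sigma,\chi)$ can then be.

Let $d$ denote a fundamental discriminant, $\chi_d$ its character, and $\log_j$ the $j$-fold iterated logarithm. Littlewood [13] deduced from the Generalized Riemann Hypothesis (GRH) that $L(1,\chi_d)\le (2+o(1))e^\gamma\log_2|d|$, and Chowla [5] found values of half this size. Montgomery and Vaughan [16] conjectured that the proportion of $|d|\le x$ with
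$$
L(1,\chi_d)\ge e^\gamma(\log_2x+\log_3x+c) \tag{1.1}
$$
lies, when $c=0$, between $x^{-a}$ and $x^{-b}$ for some $0<b<a<1$.

Assuming GRH, Granville and Soundararajan [9] produced solutions of (1.1) for every $c<-\log(2\log 2)=-0.3266\ldots$. Darbar and Maiti [6] did so by resonance, again on GRH, for every $c<-0.4559\ldots$. Unconditionally, [9] gives only $c=-\log_4x-O(1)$. Our first result goes past the conditional theorems and needs no hypothesis. Put
$$
C=\gamma-\log\frac{\Gamma(1/4)^4}{8\pi^2}=-0.2059\ldots .
$$

**Theorem 1.** *Fix $\epsilon>0$. For all large $x$ there are at least $\sqrt x$ fundamental discriminants $0<d\le x$ with*
$$
L(1,\chi_d)\ge e^\gamma(\log_2x+\log_3x+C-\epsilon).
$$
*More generally, for fixed $0<\alpha\le\frac12$ and large $x$, at least $x^{1-\alpha}$ such $d$ satisfy (1.1) with $c=C+\log(2\alpha)-\epsilon$.*

Thus the lower bound conjectured by Montgomery and Vaughan holds once their threshold is lowered by $0.206\,e^\gamma$. We fall short of the conjecture itself, which requires $c=0$.

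Inside the critical strip, Montgomery [15] showed that $\log|\zeta(\sigma+it)|$ gets as large as a constant times $(\log t)^{1-\sigma}/(\log_2t)^\sigma$, and conjectured that this is the true order. The same is expected of quadratic $L$-functions. Lamzouri [12] proved the corresponding lower bound on GRH (see also [6]), while his unconditional argument gives the smaller order $(\log |d|)^{1-\sigma}/\log_2|d|$. We obtain the expected order unconditionally. For $\frac12<\sigma\le1$ let
$$
I(\sigma)=\int_0^\infty\Big(\frac{\sinh t}{t}\Big)^{1/\sigma}\frac{t\,dt}{\cosh^2t},
$$
so that $I(1)=1$.

**Theorem 2.** *Fix $\frac12<\sigma<1$ and $\epsilon>0$. For all large $x$ there are at least $\sqrt x$ fundamental discriminants $0<d\le x$ with*
$$
L(\sigma,\chi_d)\ge\exp\Big((c(\sigma)-\epsilon)\frac{(\log x)^{1-\sigma}}{(\log_2x)^\sigma}\Big),
\qquad c(\sigma)=\Big(1-\frac1{2\sigma}\Big)^{1-\sigma}\frac{I(\sigma)^\sigma}{1-\sigma}.
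$$

The only arithmetic inputs to these two theorems are the prime number theorem (also modulo $4$) and the Pólya–Vinogradov inequality. For small values, for negative discriminants and for prime conductors we do need information on zeros.

**Theorem 3.** *Let $\frac12\le\theta<1$, and suppose that no $L$-function of a real Dirichlet character vanishes in $\operatorname{Re}s>\theta$. Fix $\epsilon>0$ and a sign, and put*
$$
\tau=\log_2x+\log_3x+C+\log(2-2\theta)-\epsilon .
$$
*Consider the fundamental discriminants of the given sign for which $|d|\le x$ is prime. For all large $x$, at least $x^\theta$ of them satisfy $L(1,\chi_d)\ge e^\gamma\tau$, and at least $x^\theta$ of them satisfy $L(1,\chi_d)\le\zeta(2)/(e^\gamma\tau)$.*

On GRH this improves the constant of [9] in both directions. The preprint [18] asserts the hypothesis with $\theta=\frac78$, which gives the constant $C-\log4=-1.592\ldots$. Theorems 1 and 2 do not depend on that work.

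Our proofs use Soundararajan's resonance method [19]. As in the work of Aistleitner [1], Bondarenko and Seip [4], and Aistleitner, Mahatab and Munsch [2] on $\zeta(s)$, we discard the off-diagonal terms by positivity. Then the number of terms in the resonator matters, and not its length. Sums of $\chi_d(n)$ over all $d\le x$ can be negative, so we average over $d=\ell\ell'$ instead, where the sum becomes a square.

This is the positivity behind Delsarte's inequalities for codes [7], the codewords here being the vectors $\big((\frac p\ell)\big)_{p}$. Accordingly our resonator is a weighted version of the extremal function in the first bound of McEliece, Rodemich, Rumsey and Welch [14]. We construct it by the eigenvector method of Friedman and Tillich [8] and Navon and Samorodnitsky [17].

## 2. Constructing the resonator

Fix $\frac12<\sigma\le1$. Given $z$, let $P=\prod_{p\le z}p$. Let $V$ be the set of functions $v$ from the primes $p\le z$ to $\{\pm1\}$, extended multiplicatively to the divisors of $P$. A real function $F$ on $V$ has a unique expansion
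$$
F(v)=\sum_{m\mid P}\hat F(m)v(m),
$$
and its mean value over $V$ is $\langle F\rangle=\hat F(1)$. We write $F\succeq0$ if every $\hat F(m)$ is non-negative. This property is preserved by sums and products. The Euler product
$$
E(v)=\prod_{p\le z}\Big(1-\frac{v(p)}{p^\sigma}\Big)^{-1}=\prod_{p\le z}\frac{1+v(p)p^{-\sigma}}{1-p^{-2\sigma}}
$$
takes positive values and satisfies $E\succeq0$.

**Proposition 2.1.** *Fix $\beta>0$ and $\epsilon>0$. Let $x$ be large, and let $z\ge(\log x)^2$. There exist a real number $\lambda$ and a function $R\succeq0$, with at most $x^\beta$ non-zero coefficients, such that*
$$
\langle R^2\rangle=1\qquad\text{and}\qquad (E-\lambda)R\succeq0. \tag{2.1}
$$
*If $\sigma=1$ then*
$$
\lambda\ge e^\gamma(\log_2x+\log_3x+C+\log(2\beta)-\epsilon), \tag{2.2}
$$
*and if $\sigma<1$ then*
$$
\log\lambda\ge\Big(\frac{\beta^{1-\sigma}I(\sigma)^\sigma}{1-\sigma}-\epsilon\Big)\frac{(\log x)^{1-\sigma}}{(\log_2x)^\sigma}. \tag{2.3}
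$$

We first describe how strongly each prime is to be biased. Let $t(u)=0$ for $0<u\le1$, and for $u>1$ let $t=t(u)>0$ be the solution of $(\sinh t)/t=u^\sigma$. Put
$$
\rho(u)=\frac{e^{-t}}{2\cosh t},\qquad b(u)=2\sqrt{\rho(1-\rho)}=\frac1{\cosh t},
$$
and
$$
h(u)=-\rho\log\rho-(1-\rho)\log(1-\rho)=\log(2\cosh t)-t\tanh t .
$$

**Lemma 2.2.** *We have $\int_0^\infty h(u)\,du=I(\sigma)$. Moreover*
$$
\int_0^\infty\frac{b(u)}{u^\sigma}\,du=\frac{I(\sigma)}{1-\sigma}\quad\text{if }\sigma<1,
\qquad
\int_1^\infty\frac{b(u)}{u}\,du=C+\log2\quad\text{if }\sigma=1 .
$$

*Proof.* We have $dh/dt=-t/\cosh^2t$, and $uh(u)\to0$ as $u\to\infty$ since $\sigma>\frac12$. Integration by parts gives the first assertion. Likewise $u^{1-\sigma}b(u)\to0$, so for $\sigma<1$
$$
\int_0^\infty\frac{b(u)}{u^\sigma}\,du=\frac1{1-\sigma}\int_0^\infty u^{1-\sigma}\frac{\sinh t}{\cosh^2t}\,dt=\frac1{1-\sigma}\int_0^\infty\frac{ut}{\cosh^2t}\,dt=\frac{I(\sigma)}{1-\sigma}.
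$$

If $\sigma=1$ then $du/u=(\coth t-1/t)\,dt$, and so
$$
\int_1^\infty\frac{b(u)}u\,du=\int_0^\infty\Big(\frac1{\sinh t}-\frac1{t\cosh t}\Big)dt .
$$
As $\delta\to0$ we have $\int_\delta^\infty dt/\sinh t=\log(2/\delta)+o(1)$. Also, as $s\to0^+$,
$$
\int_0^\infty\frac{t^{s-1}}{\cosh t}\,dt=2\Gamma(s)L(s,\chi_{-4})=\frac1s-\gamma+2L'(0,\chi_{-4})+O(s).
$$
Lerch's formula gives $2L'(0,\chi_{-4})=\log(\Gamma(1/4)^4/8\pi^2)$, so the constant term here is $-C$. Hence $\int_\delta^\infty dt/(t\cosh t)=\log(1/\delta)-C+o(1)$, and the last assertion follows. $\square$

*Proof of Proposition 2.1.* Let $K$ be a large constant, on which implied constants may depend, and set
$$
y=\frac{\beta}{I(\sigma)}\log x\,\log_2x .
$$
Then $Ky\le z$ for large $x$. Put $\rho_p=\rho(p/y)$ and $b_p=b(p/y)$ for $p\le Ky$, and $\rho_p=b_p=0$ for $Ky<p\le z$. Define
$$
\psi(v)=\prod_{p\le z}\big(\sqrt{1-\rho_p}+\sqrt{\rho_p}\,v(p)\big),
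\qquad\text{so that}\qquad
\psi(v)^2=\prod_{p\le z}(1+b_pv(p)).
$$

We begin by discarding most of the coefficients of $\psi$. The numbers $\hat\psi(m)^2$ form a probability distribution on the divisors of $P$, in which the events $p\mid m$ are independent with probabilities $\rho_p$. Under this distribution $-\log\hat\psi(m)^2$ is a sum of independent random variables, one for each $p\le Ky$. The variable belonging to $p$ has mean $h(p/y)$ and variance $t^2/\cosh^2t\le1$, where $t=t(p/y)$.

The sum therefore has variance at most $\pi(Ky)\ll\log x$. By the prime number theorem and Lemma 2.2, its mean is
$$
\sum_{p\le Ky}h(p/y)=(1+o(1))\frac y{\log y}\int_0^Kh(u)\,du\le(\beta-\eta)\log x
$$
for some $\eta=\eta(K)>0$. Let $\mathcal M$ be the set of $m\mid P$ with $\hat\psi(m)^2\ge x^{-\beta}$, and let $\psi_0(v)=\sum_{m\in\mathcal M}\hat\psi(m)v(m)$. Then $|\mathcal M|\le x^\beta$ and $\langle\psi_0^2\rangle\le1$, and Chebyshev's inequality gives
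$$
\langle(\psi-\psi_0)^2\rangle=\sum_{m\notin\mathcal M}\hat\psi(m)^2\ll\frac1{\log x}. \tag{2.4}
$$

Next we bound $\langle E\psi_0^2\rangle$ from below. With $w_p=\operatorname{artanh}(p^{-\sigma})$ we have
$$
\log E(v)=\sum_{p\le z}\Big(w_pv(p)-\tfrac12\log(1-p^{-2\sigma})\Big).
$$
Give $V$ the probability measure with density $\psi^2$ relative to the uniform one. The $v(p)$ are then independent with means $b_p$, and $v(p)=1$ for $p\le y$. So $\log E$ has mean
$$
\mu=\sum_{p\le z}\Big(w_pb_p-\tfrac12\log(1-p^{-2\sigma})\Big)
$$
and variance at most $\sum_{p>y}w_p^2\ll y^{1-2\sigma}$.

Put $\Delta=y^{(1-2\sigma)/4}$, and let $G$ be the set of $v$ with $\log E(v)\ge\mu-\Delta$. By Chebyshev's inequality, $\langle\psi^2\mathbf 1_G\rangle\ge1-O(\Delta^2)$. Since $\Delta\gg(\log x)^{-1/2}$, the triangle inequality and (2.4) give $\langle\psi_0^2\mathbf 1_G\rangle\ge1-O(\Delta)$. As $E$ is positive everywhere,
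$$
\langle E\psi_0^2\rangle\ge e^{\mu-\Delta}\langle\psi_0^2\mathbf 1_G\rangle\ge e^\mu(1-O(\Delta)). \tag{2.5}
$$

Now consider the matrix with entries $\langle E(v)v(m)v(n)\rangle$ for $m,n\in\mathcal M$. It is symmetric, and its entries are non-negative because $E\succeq0$. Let $\lambda$ be its largest eigenvalue. By the Perron–Frobenius theorem, $\lambda$ has a unit eigenvector $(r(m))$ with all $r(m)\ge0$. We take
$$
R(v)=\sum_{m\in\mathcal M}r(m)v(m).
$$
For $m\in\mathcal M$, the $m$-th coefficient of $(E-\lambda)R$ vanishes by the eigenvalue equation. For $m\notin\mathcal M$ it equals the $m$-th coefficient of $ER$, which is non-negative. This proves (2.1). Testing the matrix against the coefficients of $\psi_0$ and using (2.5), we find that
$$
\lambda\ge e^\mu(1-O(\Delta)).
$$

It remains to evaluate $\mu$. If $\sigma=1$ then the prime number theorem gives
$$
\begin{aligned}
\mu&=-\sum_{p\le y}\log\Big(1-\frac1p\Big)+\sum_{y<p\le Ky}\frac{b(p/y)}p+O\Big(\frac1y\Big)\\
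&=\log(e^\gamma\log y)+\frac1{\log y}\Big(\int_1^K\frac{b(u)}u\,du+o(1)\Big).
\end{aligned}
$$
Hence $\lambda\ge e^\gamma\big(\log y+\int_1^Kb(u)\,du/u+o(1)\big)$. Here $\log y=\log_2x+\log_3x+\log\beta$, so (2.2) follows from Lemma 2.2 on taking $K$ large.

If $\sigma<1$ then
$$
\mu=\sum_{p\le Ky}\frac{b(p/y)}{p^\sigma}+O(1)=(1+o(1))\frac{y^{1-\sigma}}{\log y}\int_0^K\frac{b(u)}{u^\sigma}\,du,
$$
and (2.3) follows in the same way. $\square$

We record two consequences. Multiplying the second relation of (2.1) by $R$, and adding $\epsilon R^2$, we obtain
$$
F:=(E-\lambda+\epsilon)R^2\succeq0,\qquad\hat F(1)\ge\epsilon. \tag{2.6}
$$
By the Cauchy–Schwarz inequality,
$$
R(v)^2\le x^\beta\qquad\text{for all }v\in V. \tag{2.7}
$$

## 3. Proof of Theorems 1 and 2

Fix $\frac12<\sigma\le1$ and $0<\beta<1-\frac1{2\sigma}$. Take $z=(\log x)^2$, and let $R$ and $\lambda$ be as in Proposition 2.1.

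Let $\mathcal A$ be the set of primes $\ell\equiv1\pmod4$ in $(\frac12\sqrt x,\sqrt x]$, so that $|\mathcal A|\asymp\sqrt x/\log x$. To each ordered pair $(\ell,\ell')\in\mathcal A^2$ attach the character
$$
\chi(n)=\Big(\frac n\ell\Big)\Big(\frac n{\ell'}\Big),
$$
and let $v\in V$ be its restriction to the primes up to $z$. If $\ell\ne\ell'$ then $d=\ell\ell'\le x$ is a fundamental discriminant and $\chi=\chi_d$. Write $\mathbb E$ for the average over all pairs, including those with $\ell=\ell'$. For every positive integer $n$,
$$
\mathbb E\,\chi(n)=\Big(\frac1{|\mathcal A|}\sum_{\ell\in\mathcal A}\Big(\frac n\ell\Big)\Big)^2\ge0. \tag{3.1}
$$

Set $N=x^{1/(2\sigma)}(\log x)^4$, let $P^+(n)$ be the largest prime factor of $n$, and define
$$
\Phi=E(v)+\sum_{\substack{n\le N\\P^+(n)>z}}\frac{\chi(n)}{n^\sigma}.
$$
This differs from the truncation $\sum_{n\le N}\chi(n)n^{-\sigma}$ only through the integers $n>N$ with $P^+(n)\le z$. We bound their contribution by Rankin's trick, with $\delta=(2\sigma-1)/4$:
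$$
\sum_{\substack{n>N\\P^+(n)\le z}}\frac1{n^\sigma}\le N^{-\delta}\prod_{p\le z}(1-p^{\delta-\sigma})^{-1}\le N^{-\delta}\exp\big(O((\log x)^{3/2-\sigma})\big)=o(1).
$$
Therefore, for every pair,
$$
|\Phi|\ll N^{1-\sigma}\log x. \tag{3.2}
$$
When $\ell\ne\ell'$, the Pólya–Vinogradov inequality and partial summation give
$$
\sum_{n>N}\frac{\chi_d(n)}{n^{\sigma}}\ll N^{-\sigma}\sqrt x\log x\ll\frac1{\log x}.
$$
For these pairs we thus have, uniformly,
$$
L(\sigma,\chi_d)=\Phi+o(1). \tag{3.3}
$$

Now observe that
$$
(\Phi-\lambda+\epsilon)R(v)^2=F(v)+R(v)^2\sum_{\substack{n\le N\\P^+(n)>z}}\frac{\chi(n)}{n^\sigma}.
$$
We have $v(m)=\chi(m)$ for $m\mid P$. So by (2.6), and since $R^2\succeq0$, the right side is a linear combination of values $\chi(n)$ with non-negative coefficients that do not depend on the pair. The coefficient of $\chi(1)$ is at least $\epsilon$. From (3.1) we deduce that
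$$
\mathbb E\,(\Phi-\lambda+\epsilon)R(v)^2\ge\epsilon. \tag{3.4}
$$

Only pairs with $\Phi>\lambda-\epsilon$ contribute positively to (3.4). Since $\lambda\ge\epsilon$, the bounds (2.7) and (3.2) show that the quantity being averaged is $O(x^\beta N^{1-\sigma}\log x)$ on these pairs. Their number is therefore
$$
\gg\frac{|\mathcal A|^2}{x^\beta N^{1-\sigma}\log x}=x^{\kappa+o(1)},
\qquad\text{where}\quad\kappa=\frac32-\frac1{2\sigma}-\beta>\frac12 .
$$
At most $\sqrt x$ of them have $\ell=\ell'$, and each $d$ arises from only two pairs. By (3.3), there are at least $x^{\kappa+o(1)}$ fundamental discriminants $0<d\le x$ with
$$
L(\sigma,\chi_d)\ge\lambda-2\epsilon. \tag{3.5}
$$

For Theorem 1 take $\sigma=1$ and $\beta=\alpha-\eta$ with $\eta>0$ small, so that $\kappa=1-\alpha+\eta$, and insert (2.2) in (3.5). For Theorem 2 take $\beta=1-\frac1{2\sigma}-\eta$, so that $\kappa=\frac12+\eta$, and insert (2.3). Since $\eta$ and $\epsilon$ may be taken arbitrarily small, both theorems follow.

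## 4. Proof of Theorem 3

We use the standard consequence of the explicit formula that, under our hypothesis, every non-principal real character $\chi\pmod q$ satisfies
$$
\sum_{p\le t}\chi(p)\log p\ll t^\theta\log^2(qt)\qquad(t\ge2). \tag{4.1}
$$
Apply Proposition 2.1 with $\sigma=1$, $z=(\log x)^{4/(1-\theta)}$ and $\beta=1-\theta-\eta$, where $\eta>0$ is small.

Let $\mathcal B$ be the set of primes $\ell\in(x/2,x]$ in the class $1$ or $3\pmod4$, according as the given sign is $+$ or $-$. Put $d=\pm\ell$ accordingly, so that $\chi_d(n)=(\frac n\ell)$, and let $v\in V$ be the restriction of $\chi_d$. By (4.1) and partial summation,
$$
\sum_{p>z}\frac{\chi_d(p)}p\ll z^{\theta-1}\log^2(xz)\ll\frac1{(\log x)^{2}}.
$$
Hence
$$
L(1,\chi_d)=E(v)\Big(1+O\Big(\frac1{\log x}\Big)\Big). \tag{4.2}
$$

Let $\mathbb E$ now denote the average over $\ell\in\mathcal B$ with weights proportional to $\log\ell$. If $m\mid P$ and $m>1$, then $\ell\mapsto(\frac m\ell)$ and $\ell\mapsto(\frac{-m}\ell)$ are non-principal real characters modulo $4m$. We detect the class of $\ell$ modulo $4$ by $\frac12(1\pm(\frac{-1}\ell))$, and apply (4.1) with $\log m\ll z$. This gives
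$$
\mathbb E\,v(m)\ll x^{\theta-1}z^2. \tag{4.3}
$$

Let $s=\pm1$, and write $sv$ for the element $p\mapsto s\,v(p)$ of $V$. By (2.6), the sum of the absolute values of the coefficients of $F$ is the value of $F$ at the constant function $1$. By (2.7) and Mertens' theorem this value is $O(x^\beta\log z)$. Therefore (4.3) yields
$$
\mathbb E\,F(sv)\ge\epsilon-O(x^{\beta+\theta-1}z^2\log z)\ge\frac\epsilon2 .
$$
Now $F(sv)\ll x^\beta\log z$ always, and $F(sv)>0$ only if $E(sv)>\lambda-\epsilon$. So the number of $\ell\in\mathcal B$ with $E(sv)>\lambda-\epsilon$ is $\gg x^{1-\beta}/(\log x\log z)$, which exceeds $x^\theta$ for large $x$.

For $s=1$, these primes give the large values, by (4.2) and (2.2). For $s=-1$ we use
$$
E(v)E(-v)=\prod_{p\le z}\Big(1-\frac1{p^2}\Big)^{-1}\le\zeta(2)
$$
to get $E(v)\le\zeta(2)/(\lambda-\epsilon)$, and (4.2) and (2.2) give the small values. Since $\eta$ and $\epsilon$ may be taken arbitrarily small, Theorem 3 follows.

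*Remark.* The constant $C$ comes from the first of the bounds in [14]. That bound is not the best one known for codes (see [3] for an account of recent improvements), so $C$ can probably be raised a little. The probabilistic model of [9] predicts that (1.1) is soluble for all $c<0.8187\ldots$.
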